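# The exact constant in the k-unit prophet inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** A gambler sees independent nonnegative values in sequence and keeps at most $k$ of them. A prophet keeps the $k$ largest. We determine, for every $k$, the largest fraction $\rho_k$ of the prophet's expected reward that the gambler can always obtain. In particular $\rho_2\approx0.6269$, which closes the gap $[0.6148,\,0.6269]$ left by Jiang, Ma and Zhang. For every $k\ge2$ the result strictly improves the best known guarantee. We also show that $\sqrt k\,(1-\rho_k)$ converges, and we identify the limit.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent, nonnegative and integrable. Their distributions and their order of arrival are known. Each value must be accepted or rejected on arrival, and at most $k$ may be accepted. Let ALG be the optimal expected sum of the accepted values, and let PROPH be the expected sum of the $k$ largest values. The problem is to find
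$$\rho_k=\inf \mathrm{ALG}/\mathrm{PROPH},$$
where the infimum is over all $n$ and all distributions.

### Previous results

- The classical prophet inequality of Krengel, Sucheston and Garling gives $\rho_1=1/2$ [KS].
- Hajiaghayi, Kleinberg and Sandholm [HKS] proved $1-O(\sqrt{\log k/k})\le\rho_k\le1-\Omega(1/\sqrt k)$.
- Alaei [A] proved $\rho_k\ge1-1/\sqrt{k+3}$.
- Jiang, Ma and Zhang [JMZ1] found the tight ratio $\gamma_k$ against the *ex-ante relaxation*, a larger benchmark in which the capacity need only hold in expectation. The numbers $\gamma_k$ had appeared for Poisson arrivals in [WTB].

To my knowledge, $\rho_k\ge\gamma_k$ is the best known guarantee, and its best explicit asymptotic form is $1-(\sqrt{2/\pi}+o(1))/\sqrt k$ [WTB, JMZ1]. For $k=2$, [JMZ1] also gives an instance with ratio $0.6269$. The later paper [JMZ2] computes the tight ratio for given type distributions by linear programming. I know of no determination of $\rho_k$ for any $k\ge2$.

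### New results

Fix $k\ge2$. Let $N$ be a rate-one Poisson process, with $N_\infty=\infty$. Put
$$Q(t)=\mathbb E(N_t\wedge k),\qquad D(t)=k-Q(t),\qquad 
\theta_k=\inf_\tau\frac{\mathbb E(N_\tau\wedge k)}{\mathbb E\,Q(\tau)} .$$
The infimum is over stopping times $\tau\in[0,\infty]$ that are not almost surely zero.

**Theorem 1.** *For every $k\ge2$,*
$$\rho_k=\theta_k=\min_{0\le t_1\le\dots\le t_{k-1}}\ \frac{k-\sum_{j=1}^{k-1}(k-j)\,g_j}{k+1-\sum_{j=1}^{k-1}D(t_j)\,g_j},\tag{1}$$
*where $g_j=\mathbb P(N_{t_i}\ge i\text{ for }1\le i<j,\ N_{t_j}=j-1)$. Moreover $\rho_k>\gamma_k$.*

For example,
$$\rho_2=\min_{t\ge0}\frac{2-e^{-t}}{3-(2+t)e^{-2t}} .$$
The last row of the following table is a numerical evaluation of (1).

| $k$ | 2 | 3 | 4 |
|---|---|---|---|
| previous guarantee $\gamma_k$ | 0.615 | 0.674 | 0.712 |
| exact ratio $\rho_k$ | 0.627 | 0.685 | 0.722 |

The main step is a sharp decoupling inequality, in the sense of [dlPG]. For $\mathbf p\in[0,1]^n$, let $F(\mathbf p)=\mathbb E(S\wedge k)$, where $S$ is a sum of independent Bernoulli$(p_i)$ variables.

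**Theorem 2.** *Let $\xi_1,\dots,\xi_n\in\{0,1\}$ be adapted to a filtration $(\mathcal F_i)$, and let $p_i=\mathbb P(\xi_i=1\mid\mathcal F_{i-1})$. Then*
$$\mathbb E\big[(\xi_1+\dots+\xi_n)\wedge k\big]\ \ge\ \theta_k\,\mathbb E F(p_1,\dots,p_n).$$
*The constant is best possible.*

**Theorem 3.** *Let $W$ be a standard Brownian motion, and put*
$$c_*=\sup_{\tau}\frac{\mathbb E[W_1^+\mathbf 1_{\{\tau=1\}}]}{\mathbb E\tau},$$
*over stopping times $\tau\le1$ with $\mathbb E\tau>0$. Then $\rho_k=1-(c_*+o(1))/\sqrt k$, and $\sqrt{\pi/8}\le c_*\le1/\sqrt2$.*

### Method

One construction in our proof has a parallel in the work of Janssen, van Leeuwaarden and Sanders on admission control in many-server queues [JLS]. They replace a sequence of local probabilities by its running product, a global *profile*. A Laplace transform of that profile then links the discrete system to a continuous one.

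We do the same with the probabilities $p_i$. The logarithm of the Laplace transform serves as the penalty in a Poisson stopping problem, and the value of that problem is a submartingale. Where [JLS] compares the two systems asymptotically, we need an exact comparison. Theorem 3 uses a similar square-root scaling. No theorem of [JLS] is needed.

## 2. The upper bound

**Lemma 4.** $\rho_k\le\theta_k$.

*Proof.* Fix a stopping time $\tau$ and numbers $T,\delta>0$. Put
$$\nu=\lceil(\tau\wedge T)/\delta\rceil,\qquad \xi_i=\mathbf 1\{N_{i\delta}>N_{(i-1)\delta}\},\qquad X_i=\mathbb P(\nu\ge i)\,\xi_i$$
for $i\le\lceil T/\delta\rceil$. Present the items in decreasing order of $i$.

Let $I_i$ indicate that $\xi_i=1$ and the gambler accepts item $i$. Then $I_i$ depends on $N$ only through its increments after time $(i-1)\delta$. It is therefore independent of $\{\nu\ge i\}$, and
$$\mathrm{ALG}=\mathbb E\sum_{i\le\nu}I_i\le\mathbb E(N_{\nu\delta}\wedge k)\le\mathbb E(N_\tau\wedge k)+\delta .$$
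The prophet takes the nonzero items of smallest index, so
$$\mathrm{PROPH}=\sum_m\mathbb P(\nu=m)\,\mathbb E\big[\mathrm{Bin}(m,1-e^{-\delta})\wedge k\big].$$
This tends to $\mathbb EQ(\tau)$ as $\delta\to0$ and then $T\to\infty$. ∎

In particular $\theta_k\ge1/2$, by [A]. We also need explicit upper bounds on $\theta_k$. For every stopping time $\sigma$,
$$\theta_k\le\frac{\mathbb E[(1+N_\sigma)\wedge k]}{1+\mathbb EQ(\sigma)}.\tag{2}$$
To see this, stop at time $\varepsilon$ if no jump has occurred, and otherwise run $\sigma$ from the first jump. The numerator in the definition of $\theta_k$ is then $(1-e^{-\varepsilon})\mathbb E[(1+N_\sigma)\wedge k]$. The denominator is at least $e^{-\varepsilon}Q(\varepsilon)+(1-e^{-\varepsilon})\mathbb EQ(\sigma)$. Let $\varepsilon\to0$.

Write $\eta_k=1/\theta_k-1$ and $b_j=j^je^{-j}/j!$. Stirling's bound gives $b_j\le(2\pi j)^{-1/2}$. The inequality $y^+\le(y+a)^2/(4a)$, valid for $a>0$, gives
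$$\mathbb E(N_t-k)^+\le\frac{t}{4(k-t)}\qquad(t<k).\tag{3}$$

**Lemma 5.** *We have $\eta_2>0.5948$, $\eta_3>3/7$, and $\eta_k\ge1/(k-1)$ for $k\ge4$. Also $\sqrt k\,\eta_k>0.469$ for all $k\ge2$, and $\liminf\sqrt k\,\eta_k\ge\sqrt{\pi/8}$.*

*Proof.* In (2), take $\sigma=t$ if $N_t=0$, and $\sigma=\infty$ otherwise. This gives
$$\theta_k\le\frac{k-(k-1)e^{-t}}{k+1-e^{-t}D(t)}.$$
For $k=2$ and $t=1.23$, the right side is below $0.627$. For $k=3$ and $t=1$, it equals $(3-2/e)/(4-5.5/e^2)<0.7$. For $k\ge4$ and $t=1$, it is at most $(k-1)/k$ exactly when $(k-1)Q(1)\ge e$. This holds because $Q(1)\ge3-5.5/e>0.97$.

Next let $B$ be the first time $t$ with $1+N_t=t$. It has the classical Borel law $\mathbb P(B=j)=b_j/j$ for $j\ge1$. Take $\sigma=B$ if $B<k$, and $\sigma=\infty$ otherwise. Then (2) gives
$$\eta_k\ge\frac{1-\lambda_k}{\mathbb E(B\wedge k)},\qquad \lambda_k=\sum_{j<k}\frac{b_j}{j}\,\mathbb E(N_j-k)^+ .$$
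The denominator satisfies
$$\mathbb E(B\wedge k)\le(2\pi)^{-1/2}\Big(\sum_{j\le k}j^{-1/2}+k\sum_{j>k}j^{-3/2}\Big)\le\sqrt{8k/\pi}.$$
Put $r=k-1$. By (3) and Chebyshev's sum inequality,
$$\lambda_k\le\frac1{4\sqrt{2\pi}}\sum_{j=1}^{r}\frac1{\sqrt j\,(k-j)}\le\frac14\sqrt{\frac2\pi}\;\frac{1+\log r}{\sqrt r}.$$
This tends to $0$. It is always below $1/4$, since $(1+\log r)/\sqrt r\le2/\sqrt e$. Finally, $\frac34\sqrt{\pi/8}>0.469$. ∎

## 3. A Poisson stopping problem

Call $R:[0,\infty)\to[0,\infty)$ a *penalty* if it is convex and 1-Lipschitz and $R(\infty)=0$. For integers $j\ge0$, define
$$U_R(j,t)=\inf_\tau\mathbb E\big[(j+N_\tau+R(t+\tau))\wedge k\big]=\inf_\tau\mathbb E\big[(j+N_\tau)\wedge k+R(t+\tau)\big].\tag{4}$$
The two infima agree, because one may replace $\tau$ by $\infty$ whenever $j+N_\tau+R(t+\tau)\ge k$. Write $U_R(j)=U_R(j,0)$. The second form shows that, for $0<\theta\le1$,
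$$\theta\le\theta_k\iff U_{\theta D}(0)\ge\theta k.\tag{5}$$

We call $j+N$ the *level*. Unless stated otherwise, "payoff" refers to the first form in (4). We record one observation.

> **(∗)** If $R(T)-R'(T)\le1$, then the payoff is a submartingale from time $T$ on.

Indeed, $R-R'$ is nonincreasing. After time $T$, the drift of the payoff is $1+R'\ge0$ at levels below $k-1$. It is $1-R+R'\ge0$ at level $k-1$, and $0$ at higher levels.

**Lemma 6.** *Let $R$ be a $C^1$ penalty. Put $U=U_R$ and $w(j,t)=U(j+1,t)-U(j,t)$.*

1. *$U(j,t)-R(t)$ is nondecreasing in $t$.*
2. *There are finite times $t_0\le\dots\le t_{k-1}$ for which the following rule is optimal: stop as soon as the level $i$ and the time $t$ satisfy $i\ge k$ or $t\ge t_i$. Call the stop* early *if $i<k$.*
3. *Started from $(j+1,t)$, this rule stops early with probability at most $w(j,t)$.*
4. *If $j<k$ and $t\ge t_j$, then $w(j,t)\ge-R'(t)$.*

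*Proof.* Part 1 follows from the second form in (4), since $R(t+\tau)-R(t)$ is nondecreasing in $t$.

Let $j<k$. The function $U(j,\cdot)$ is continuous and at most $j+R$. By part 1 and (∗), the set where $U(j,t)=j+R(t)$ is a half-line $[t_j,\infty)$. Since $w\le1$, the $t_j$ are nondecreasing. Also $U(j,t)<k$, because with positive probability no jump occurs before $R$ falls below $1$.

The stated rule is therefore the first time at which the value equals the payoff, and this time is bounded. By standard optimal stopping theory [PS, Ch. I], the rule is optimal and the value process is a martingale until it stops. This proves part 2.

For part 3, start from level $j$ and imitate the optimal rule for level $j+1$. Stop if that rule stops early, and otherwise never stop. This saves exactly $1$ on each early stop.

For part 4, wait a time $\varepsilon$ and then act optimally. This gives
$$j+R(t)\le e^{-\varepsilon}\big(j+R(t+\varepsilon)\big)+\varepsilon\,U(j+1,t+\varepsilon)+O(\varepsilon^2).$$
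Subtract the left side, divide by $\varepsilon$, and let $\varepsilon\to0$. ∎

**The finite formula for $\theta_k$.** Let $\theta'$ be the infimum of the right side of (2), so that $\theta_k\le\theta'<1$. Take $R=\theta'D$. The definition of $\theta'$ gives $U_R(1)=R(0)+\theta'$.

Hence $\theta'$ is attained by the rule of Lemma 6, with $\sigma=\infty$ when there is no early stop. For any ordered times $t_1,\dots,t_{k-1}$, such a rule stops at level $j$ and time $t_j$ with probability $g_j$. So $\theta'$ equals the minimum in (1).

By Lemma 6(1), $U_R(1,t)\ge R(t)+\theta'$ for all $t$. Let $J$ be the first jump time. Since $R'\ge-\theta'$, any rule $\tau$ started from level $0$ costs at least
$$\mathbb E\big[R(\tau\wedge J)+\theta'\mathbf 1_{\{J\le\tau\}}\big]\ge R(0)-\theta'\,\mathbb E(\tau\wedge J)+\theta'\,\mathbb P(J\le\tau)=\theta'k .$$
By (5), $\theta'\le\theta_k$. This proves the second equality in (1).

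The next lemma compares one Bernoulli step with Poisson time. Put
$$A_p(q)=\frac{q}{1-p+pq}.$$
For $0\le p<1$, this is increasing and concave in $q\in[0,1]$, and $A_p(0)=0$.

**Lemma 7.** *Let $R_p$, $0\le p\le1$, be penalties that are jointly $C^1$ in $(p,t)$. Suppose that*
$$0\le-\partial_pR_p(t)\le A_p\big(-\partial_tR_p(t)\big)\qquad(p<1,\ t\ge0).\tag{6}$$
*Then, for all $j$ and $p$,*
$$U_{R_0}(j)\le(1-p)\,U_{R_p}(j)+p\,U_{R_p}(j+1).$$

*Proof.* We may assume $j<k$. Let $H(p)$ be the right side. It is Lipschitz, so it suffices to show that $H(p-\varepsilon)\le H(p)+o(\varepsilon)$ for each $p\in(0,1)$.

Apply Lemma 6 to $R_p$. Run the optimal rules from levels $j$ and $j+1$ on the same Poisson path. Let $\tau_0,\tau_1$ be their stopping times, and let $E_0,E_1$ be the events that they stop early. Since the thresholds are ordered, $E_1\subseteq E_0$, and $\tau_0\le\tau_1$ on $E_1$.

Both value processes are martingales up to time $\tau_0$. For the upper one, note that it cannot stop early before $\tau_0$, and that its value is constant once it reaches level $k$. Put $\omega=w(j+N_{\tau_0},\tau_0)$, which vanishes off $E_0$. Then
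$$w(j,0)=\mathbb E[\omega;E_0].$$

Let $\alpha(t)=A_p(-\partial_tR_p(t))$, which is nonincreasing in $t$. By the Markov property and Lemma 6(3),
$$\mathbb E[\alpha(\tau_1);E_1]\le\mathbb E[\alpha(\tau_0);E_1]\le\mathbb E[\alpha(\tau_0)\,\omega;E_0].$$

Now use the same two rules with the penalty $R_{p-\varepsilon}$. By (6) and dominated convergence,
$$\begin{aligned}H(p-\varepsilon)-H(p)&\le\varepsilon\Big(-w(j,0)+(1-p)\,\mathbb E[\alpha(\tau_0);E_0]+p\,\mathbb E[\alpha(\tau_1);E_1]\Big)+o(\varepsilon)\\&\le\varepsilon\,\mathbb E\big[-\omega+\alpha(\tau_0)(1-p+p\omega);E_0\big]+o(\varepsilon).\end{aligned}$$
On $E_0$, Lemma 6(4) gives $\alpha(\tau_0)\le A_p(\omega)=\omega/(1-p+p\omega)$. So the last expectation is nonpositive. ∎

## 4. A Laplace-transform inequality

In this section and the next, $\theta=\theta_k$ and $\eta=\eta_k$. For $0<q<1$, put
$$C_q(p)=\int_0^pA_y(q)\,dy=-\frac q{1-q}\log(1-p+pq),\qquad L(q)=\min_{t\ge0}\big(\theta D(t)+qt\big).$$
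If $S$ is a sum of independent Bernoulli$(p_i)$ variables, then $\sum_iC_q(p_i)=-\frac q{1-q}\log\mathbb Eq^S$. For $S=N_t$, the same expression equals $qt$.

The function $\theta(D-D')$ decreases from $\theta(k+1)>1$ to $0$. Let $t_*$ be the time at which it equals $1$, and put $q_*=-\theta D'(t_*)$. Since $D(t)\le k\,\mathbb P(N_t<k)=-kD'(t)$, we have $q_*\ge1/(k+1)$.

**Proposition 8.** *For all $q\in[q_*,\theta]$, all $n$ and all $\mathbf p\in[0,1]^n$,*
$$\Psi(\mathbf p):=\theta\big(k-F(\mathbf p)\big)+\sum_iC_q(p_i)\ \ge\ L(q).$$

We first need a binomial estimate. Put $r=k-1$. For $M\sim\mathrm{Bin}(m,p)$ with $0<p<1$, write
$$\ell=\mathbb P(M<r),\qquad a=\mathbb P(M=r),\qquad h=\mathbb P(M>r).$$

**Lemma 9.** *If $m>r$, then $(1-p)\,a\,(\ell+a)<\ell\,(\eta+h)$.*

*Proof.* Put $d=m-r\ge1$, $x=(1-p)a$ and $z=(d+1)p/r$. Then $\ell\ge\mathbb P(M=r-1)=x/z$. It therefore suffices to show that
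$$x+(za-h)<\eta.\tag{7}$$

The term $x=\binom mr p^r(1-p)^{d+1}$ is largest at $p=r/(m+1)$. The sequence $jb_j$ is increasing, because its successive ratios are $(1+1/j)^{j+1}/e>1$. Hence
$$x\le b_r\,\frac{(d+1)\,b_{d+1}}{(m+1)\,b_{m+1}}\le b_r .$$

For the second term, $\partial h/\partial p=d\,a/(1-p)$ gives
$$\frac{\partial}{\partial p}(za-h)=\frac{(m+1)\,a}{r(1-p)}\,\big(1-(d+1)p\big).$$
So $za-h$ is largest at $p=1/(d+1)$. Let $a_0$ be the value of $a$ there. At that point,
$$z=\frac1r,\qquad \mathbb P(M=r+1)=\frac{a_0}{r+1},\qquad \mathbb P(M=r-1)=\frac{rd}{d+1}\,a_0\ge\frac{r a_0}2 .$$
It follows that, for every $p$,
$$za-h\le\frac{a_0}{r(r+1)},\qquad\text{and}\qquad a_0\le\frac2{r+2}.$$

Suppose $r=1$, so that $a_0=(d/(d+1))^d$. If $d=1$, then $x=2p(1-p)^2\le8/27$, and the left side of (7) is at most $8/27+1/4<0.55$. If $d\ge2$, it is at most $1/e+2/9<0.591$. Both bounds are below $\eta_2$.

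Suppose $r\ge2$. The left side of (7) is at most
$$e_r=\frac1{\sqrt{2\pi r}}+\frac2{r(r+1)(r+2)}.$$
We have $e_2<0.37<3/7$, $e_3<0.27<1/3$ and $e_4<0.22<1/4$. The sequence $\sqrt{r+1}\,e_r$ is decreasing, and it is below $0.461$ at $r=5$. In every case Lemma 5 gives (7). ∎

*Proof of Proposition 8.* Among the minimisers of $\Psi$ on $[0,1]^n$, choose one with the fewest nonzero coordinates. Let $S^{(i)}$ be the Bernoulli sum without its $i$th term. Then
$$\partial_i\Psi=A_{p_i}(q)-\theta\,\mathbb P(S^{(i)}<k).$$
This is positive when $p_i=1$. So no minimiser has a coordinate equal to $1$.

*Step 1: the nonzero coordinates are equal.* We adapt an argument of Hoeffding [H]. Suppose $0<p_1<p_2<1$. Move these two coordinates along the curve on which
$$(1-(1-q)p_1)(1-(1-q)p_2)$$
is constant. On this curve, $C_q(p_1)+C_q(p_2)$ is constant and $p_1p_2$ is affine in $p_1+p_2$. Since $F$ is symmetric and multi-affine, $\Psi$ is also affine in $p_1+p_2$.

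The sum $p_1+p_2$ is strictly monotone on the arc $p_1<p_2$. An interior minimum therefore forces $\Psi$ to be constant on that arc. Moving until $p_1=0$ or $p_2=1$ gives a contradiction.

*Step 2: zero and nonzero coordinates cannot both occur.* Suppose that $m+1\ge1$ coordinates equal $p\in(0,1)$ and that the others, of which there is at least one, equal $0$. The first-order conditions are
$$A_p(q)=\theta(\ell+a),\qquad q\ge y:=\theta\big(\ell+(1-p)a\big).$$
Thus $A_p(y)\le\theta(\ell+a)$, which rearranges to $\ell\le(\ell+a)y$. Since $1/\theta=1+\eta$ and $\ell+a=1-h$, this says
$$\ell\,(\eta+h)\le(1-p)\,a\,(\ell+a).\tag{8}$$
If $m<r$, then $a=0$ and (8) fails. If $m>r$, then (8) contradicts Lemma 9.

It remains to treat $m=r$, where $h=0$ and $a=p^r$. Now (8) and the first-order equality become
$$\eta\sum_{i=1}^rp^{-i}\le1,\qquad 1-p=\frac{q\eta}{1-q}.\tag{9}$$
We rule this out using Lemma 5.

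- If $k\ge4$, then $\eta\ge1/r$, which contradicts (9).
- If $k=3$, then $q\ge1/4$, so $1-p\ge\eta/3>1/7$. Hence $\eta(p^{-1}+p^{-2})>\frac37\cdot\frac73=1$, a contradiction.
- If $k=2$, then (9) gives $q_*\le q\le1-\eta<0.4052$. Since $q_*\ge1/3$, we get $\eta\le2/3$, that is, $\theta\ge0.6$. Here $\theta(3+2t_*)e^{-t_*}=1$, and $0.6\cdot5.3\,e^{-1.15}>1$, so $t_*>1.15$. Therefore $q_*=(1+t_*)/(3+2t_*)>0.4056$, a contradiction.

*Step 3: the Poisson limit.* By Steps 1 and 2, the minimum $\psi_n$ of $\Psi$ on $[0,1]^n$ is attained with all coordinates equal to some $\bar p_n\ge0$. Since $C_q(p)\ge qp$,
$$\theta k\ \ge\ \psi_n\ \ge\ \theta\,\mathbb E\big(k-\mathrm{Bin}(n,\bar p_n)\big)^++q\,n\bar p_n .$$
So $n\bar p_n$ converges to some finite $t$ along a subsequence. The sequence $\psi_n$ is nonincreasing. Hence $\psi_n\ge\theta D(t)+qt\ge L(q)$ for every $n$. ∎

## 5. Proofs of Theorems 1 and 2

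### The decoupling inequality

The lines $t\mapsto L(q)-qt$, for $q\in[q_*,\theta]$, are the tangents to $\theta D$ at the points of $[0,t_*]$. Let $R^\flat$ be the maximum of these lines and $0$. It is a penalty, and it equals $\theta D$ on $[0,t_*]$. By (∗), nothing is gained by continuing past $t_*$. So (5) gives
$$U_{R^\flat}(0)\ge\theta k .$$

Fix $\varepsilon,\beta>0$. Choose a finite set $\Lambda\subset[q_*,\theta]$ such that the maximum of its lines and $0$ is at least $R^\flat-\varepsilon$ everywhere. This is possible because $R^\flat$ has compact support.

For a finite sequence $\mathbf p$, define a product profile and the logarithm of its Laplace transform:
$$f_{\mathbf p}(q)=e^{\beta L(q)}\prod_i(1-p_i+p_iq)^{\beta q/(1-q)},\qquad 
R_{\mathbf p}(t)=\frac1\beta\log\Big(1+\sum_{q\in\Lambda}e^{-\beta qt}f_{\mathbf p}(q)\Big).$$
The term indexed by $q$ equals $\exp\big(\beta[L(q)-qt-\sum_iC_q(p_i)]\big)$. Each $R_{\mathbf p}$ is a smooth penalty. The choice of $\Lambda$ and Proposition 8 give, respectively,
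$$R_\varnothing\ge R^\flat-\varepsilon,\qquad R_{\mathbf p}(0)\le\theta\big(k-F(\mathbf p)\big)+\beta^{-1}\log(1+|\Lambda|).\tag{10}$$

Append one more coordinate $p$ to $\mathbf p$. Normalise the terms inside the logarithm to get a probability measure on $\Lambda\cup\{0\}$, where the term $1$ corresponds to $q=0$. Write $\langle\cdot\rangle$ for averages under this measure. For $p<1$, Jensen's inequality gives
$$-\partial_pR_{(\mathbf p,p)}=\langle A_p(q)\rangle\le A_p(\langle q\rangle)=A_p\big(-\partial_tR_{(\mathbf p,p)}\big).$$
This is (6). Also $R_{(\mathbf p,0)}=R_{\mathbf p}$.

Now take $\xi_i$ and $p_i$ as in Theorem 2, and put $Z_i=\xi_1+\dots+\xi_i$. By Lemma 7, the process $U_{R_{(p_1,\dots,p_i)}}(Z_i)$ is a submartingale. Using (10) at both ends,
$$\theta k-\varepsilon\le\mathbb E\,U_{R_{\mathbf p}}(Z_n)\le\mathbb E(Z_n\wedge k)+\theta k-\theta\,\mathbb EF(\mathbf p)+\beta^{-1}\log(1+|\Lambda|).$$
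Letting $\beta\to\infty$ and then $\varepsilon\to0$ proves the inequality of Theorem 2.

### From decoupling to the prophet inequality

By truncation and scaling, assume $0\le X_i\le1$. Number the items so that $X_1$ arrives last, and put $G_i(x)=\mathbb P(X_i>x)$.

Let $\Delta_{i,j}$ be the marginal value of a $j$th slot when items $i,\dots,1$ remain. Set $\Delta_{i,0}=1$, and note that $\Delta_{0,j}=0$ for $j\ge1$. With $j$ slots, item $i$ adds $\mathbb E(X_i-\Delta_{i-1,j})^+$ to the optimal value. This gives the recursion of Derman, Lieberman and Ross [DLR]:
$$\Delta_{i,j}=\Delta_{i-1,j}+\int_{\Delta_{i-1,j}}^{\Delta_{i-1,j-1}}G_i(x)\,dx\qquad(j\ge1).\tag{11}$$

We construct inductively a process with $Z_0=0$ and $\mathbb P(Z_i\ge j)=\Delta_{i,j}$. If $Z_{i-1}=j$, draw $u_i$ uniformly from $(\Delta_{i-1,j+1},\Delta_{i-1,j})$. Then draw $\xi_i\sim\mathrm{Bernoulli}(p_i)$ with $p_i=G_i(u_i)$, and put $Z_i=Z_{i-1}+\xi_i$.

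The interval used in state $j$ has length $\mathbb P(Z_{i-1}=j)$. Thus $u_i$ is uniform on $(0,1)$, and (11) shows that $Z_i$ has the required law. Apply Theorem 2, with $u_i$ included in $\mathcal F_{i-1}$:
$$\mathrm{ALG}=\sum_{j=1}^k\Delta_{n,j}=\mathbb E(Z_n\wedge k)\ge\theta\,\mathbb EF\big(G_1(u_1),\dots,G_n(u_n)\big).$$

We now use Lorentz's rearrangement inequality [L]. It states that if a smooth function on $[0,1]^n$ has nonpositive mixed second partials, then among all couplings of given marginals its expectation is smallest under the comonotone coupling. The function $F$ qualifies, because $s\mapsto s\wedge k$ is concave. Every $G_i$ is nonincreasing, so
$$\mathbb EF\big(G_1(u_1),\dots,G_n(u_n)\big)\ge\int_0^1F\big(G_1(x),\dots,G_n(x)\big)\,dx=\mathrm{PROPH}.$$
Hence $\rho_k\ge\theta_k$, and Lemma 4 gives equality. A larger constant in Theorem 2 would contradict Lemma 4 through this reduction, so Theorem 2 is sharp.

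### Strict improvement

On the instances of Lemma 4, the ex-ante value is $\sum_m\mathbb P(\nu=m)\min\{m(1-e^{-\delta}),k\}$. The proofs of Lemma 4 and (2) therefore also give
$$\gamma_k\le\frac{\mathbb E[(1+N_\sigma)\wedge k]}{1+\mathbb E(\sigma\wedge k)}.$$
Take the rule $\sigma$ that attains (1). It has $t_1>0$, since $t_1=0$ gives ratio $1$. It stops at $t_1$ with positive probability, and $Q(t_1)<t_1\wedge k$. Since $Q(t)\le t\wedge k$ for all $t$, we get $\gamma_k<\theta_k$. This completes the proofs of Theorems 1 and 2. ∎

## 6. Proof of Theorem 3

**The bound $c_*\le1/\sqrt2$.** Take $c=1/\sqrt2$. Put $\varphi(x)=x-(1-e^{-2cx})/(2c)$ for $x\ge0$, and $\varphi(x)=0$ for $x<0$. Then $\varphi$ is $C^1$, it satisfies $\frac12\varphi''+c\varphi'\le c$ away from $0$, and $\varphi(x)\ge(x-c)^+$. Itô's formula gives
$$\mathbb E[W_1^+\mathbf 1_{\{\tau=1\}}]\le\mathbb E\varphi(W_\tau+c\tau)\le c\,\mathbb E\tau .$$

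**Scaling.** Now fix any $c>0$. For large $k$, put
$$\theta=1-\frac c{\sqrt k},\qquad Y_s=\frac{N_{ks}-ks}{\sqrt k},\qquad\Gamma(s,y)=\max(-cs,\;y-c).$$
For $0\le s\le1$,
$$\theta k-\big(N_{ks}+\theta(k-ks)\big)\wedge k=\sqrt k\,\big(\Gamma(s,Y_s)-Y_s\big).\tag{12}$$
Let $V_k(s,y)=\sup_{\tau\le1-s}\mathbb E\,\Gamma(s+\tau,y+Y_\tau)$. Define $V$ in the same way, with $W$ in place of $Y$.

We claim that $\varepsilon_k:=\sup|V_k-V|\to0$. Since $\Gamma$ is Lipschitz, restricting $\tau$ to a grid of $m$ equal steps changes either value by $O(m^{-1/2})$, uniformly in $k$. On the grid, all value functions are 1-Lipschitz in $y$. Backward induction bounds their difference by $m$ times the Wasserstein distance between one increment of $Y$ and one of $W$. By the central limit theorem, that distance tends to $0$ uniformly over step lengths in $[0,1]$. This proves the claim.

Next,
$$V(s,y)+cs=\sup_{\tau\le1-s}\mathbb E\big[(y+W_{1-s})^+\mathbf 1_{\{\tau=1-s\}}-c\tau\big].\tag{13}$$
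Indeed, whenever the second term of $\Gamma$ is the larger at the time of stopping, one can continue to time $1$ without loss.

**The case $c<c_*$.** By (13), $V(0,0)>0$. Truncating a rule at time $1-\delta$ changes its value by $O(\sqrt\delta)$. So for a small fixed $\delta$ and all large $k$, some rule $\tau\le1-\delta$ has $\mathbb E\Gamma(\tau,Y_\tau)\ge V(0,0)/2$.

By (3), $D(t)\le k-t+1/(4\delta)$ for $t\le(1-\delta)k$. Since $\mathbb EY_\tau=0$, identity (12) gives
$$\theta k-U_{\theta D}(0)\ge\tfrac12\sqrt k\,V(0,0)-\tfrac1{4\delta}>0$$
for large $k$. By (5), $\theta_k<1-c/\sqrt k$.

**The case $c>c_*$.** By Brownian scaling and Markov's inequality, the expectation in (13) is at most
$$\Big(\frac{c_*}{\sqrt{1-s}}+\frac{y^+}{1-s}-c\Big)\mathbb E\tau .$$
So there is $\delta>0$ such that $V=\Gamma=-cs$ whenever $s\le\delta$ and $y\le2\delta$.

Let $\sigma=\delta\wedge\inf\{s:Y_s\ge\delta\}$. For large $k$, we have $Y_\sigma\le2\delta$. For any stopping time $\tau\le1$, the Markov and Chebyshev inequalities give $\mathbb P(\sigma\le\tau)\le(\delta^{-1}+\delta^{-2})\,\mathbb E(\tau\wedge\sigma)$. Therefore, for all large $k$ and every such $\tau$,
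$$\mathbb E\Gamma(\tau,Y_\tau)\le-c\,\mathbb E(\tau\wedge\sigma)+\varepsilon_k\,\mathbb P(\sigma\le\tau)\le0 .$$

We have $D(t)\ge(k-t)^+$. With the smaller penalty $\theta(k-t)^+$, nothing is gained by continuing past time $k$. So (12) gives $U_{\theta D}(0)\ge\theta k$, and (5) gives $\theta_k\ge1-c/\sqrt k$.

The two cases and Theorem 1 show that $\sqrt k\,(1-\rho_k)\to c_*$. Lemma 5 then gives $c_*\ge\sqrt{\pi/8}$. ∎

## References

- [A] S. Alaei, Bayesian combinatorial auctions: expanding single buyer mechanisms to many buyers, *SIAM J. Comput.* 43 (2014).
- [dlPG] V. de la Peña and E. Giné, *Decoupling: From Dependence to Independence*, Springer, 1999.
- [DLR] C. Derman, G. Lieberman and S. Ross, A sequential stochastic assignment problem, *Management Sci.* 18 (1972).
- [H] W. Hoeffding, On the distribution of the number of successes in independent trials, *Ann. Math. Statist.* 27 (1956).
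- [HKS] M. Hajiaghayi, R. Kleinberg and T. Sandholm, Automated online mechanism design and prophet inequalities, AAAI 2007.
- [JLS] A. J. E. M. Janssen, J. S. H. van Leeuwaarden and J. Sanders, Scaled control in the QED regime, arXiv preprint, July 2013.
- [JMZ1] J. Jiang, W. Ma and J. Zhang, Tight guarantees for multi-unit prophet inequalities and online stochastic knapsack, SODA 2022; arXiv:2107.02058.
- [JMZ2] J. Jiang, W. Ma and J. Zhang, Tightness without counterexamples: a new approach and new results for prophet inequalities, arXiv:2205.00588.
- [KS] U. Krengel and L. Sucheston, On semiamarts, amarts, and processes with finite value, in *Probability on Banach Spaces*, Dekker, 1978.
- [L] G. G. Lorentz, An inequality for rearrangements, *Amer. Math. Monthly* 60 (1953).
- [PS] G. Peskir and A. Shiryaev, *Optimal Stopping and Free-Boundary Problems*, Birkhäuser, 2006.
- [WTB] X. Wang, V.-A. Truong and D. Bank, Online advance admission scheduling for services with customer preferences, arXiv preprint, 2018.
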